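\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\ve}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\av}[1]{\big\langle #1\big\rangle}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Cov}{Cov}

\title{The extremal current principle for non-attractive lattice gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
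We study one-dimensional driven lattice gases between two reservoirs of densities $\rho_-$ and $\rho_+$. The rates have finite range and preserve a nearest-neighbour Gibbs measure, and the flux $f$ is strictly concave. No monotonicity is assumed. The extremal current principle predicts that the stationary current tends to the minimum of $f$ between the two densities if $\rho_-\le\rho_+$, and to the maximum if $\rho_->\rho_+$. We prove the first prediction, together with the first order transition of the bulk density. We prove that the second is always an upper bound, give an explicit lower bound, and show that equality fails for a Katz--Lebowitz--Spohn model.
\end{abstract}

\section{Introduction}

A basic question about a driven lattice gas in contact with two reservoirs is which current and which bulk density it selects in the steady state. In \cite{Krug}, Krug observes that the answer can change abruptly with the boundary densities. Popkov and Sch\"utz \cite{PS} then propose a rule that involves only the flux $f$ and the densities $\rho_-$, $\rho_+$ of the left and right reservoirs. According to this \emph{extremal current principle}, the stationary current of a long system is
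\begin{equation}\label{eq:ecp}
\min_{\rho_-\le u\le\rho_+}f(u)\quad\text{if }\rho_-\le\rho_+,\qquad
\max_{\rho_+\le u\le\rho_-}f(u)\quad\text{if }\rho_->\rho_+.
\end{equation}
The rule is tested numerically in \cite{PS,HKPS} on the Katz--Lebowitz--Spohn (KLS) model \cite{KLS}. For the asymmetric simple exclusion process it follows from the work of Liggett \cite{Lig75} and from the exact solutions \cite{DEHP,SD}; see \cite{DMOX,Xu} for other kinds of reservoirs. Bahadoran \cite{Bah} proves it for a class of \emph{attractive} systems by coupling. Recently, Sch\"utz and Zahra \cite{SZ} study the boundary-induced transitions of a multi-species exchange process through its hydrodynamic equations.

The KLS model is not attractive, and the standard tools do not apply to it. Yau's method \cite{Yau} stops at the first shock, \emph{cf.}\ \cite{Set}. The compensated compactness method of Fritz and T\'oth \cite{FT} needs a symmetric part that is speeded up with the size of the system. Moreover, simulations of Antal and Sch\"utz \cite{AS} show a reentrant transition that \eqref{eq:ecp} does not predict. To our knowledge, it has been open which part of \eqref{eq:ecp} holds for general non-attractive systems.

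\subsection{Boundary conditions for conservation laws}

We first describe the difficulty at the macroscopic level. Let $f$ be strictly concave on $[0,K]$, vanish at both ends and have its maximum at $u_*$. The density should solve $\partial_tu+\partial_xf(u)=0$ on $(0,1)$. Under the boundary conditions of Bardos, le Roux and N\'ed\'elec \cite{BLN}, the two reservoirs have the capacities
\begin{equation}\label{eq:A}
A_-:=\max_{u\le\rho_-}f(u),\qquad A_+:=\max_{u\ge\rho_+}f(u).
\end{equation}
The steady current is then $\min\{A_-,A_+\}$, which equals \eqref{eq:ecp}.

These boundary conditions use all convex entropies. A non-attractive system directly provides just one, the thermodynamic entropy. Let $\theta(u)$ be the chemical potential, put $\theta_\pm=\theta(\rho_\pm)$, and define $\hat f$ by $\hat f(\theta(u))=f(u)$. The entropy relative to the left reservoir and its flux are
\begin{equation}\label{eq:pair}
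s(u):=\int_{\rho_-}^u\big(\theta(v)-\theta_-\big)dv,\qquad
q(u):=\int_{\rho_-}^us'(v)f'(v)\,dv=\int_{\theta(u)}^{\theta_-}\big(\hat f(\vartheta)-f(u)\big)d\vartheta .
\end{equation}
This pair only gives the condition $q(u)\le0$ at the left boundary, \emph{cf.}\ \cite{DL}. The condition admits two families of boundary states that contradict \eqref{eq:ecp}.
\begin{itemize}
\item[(a)] If $\rho_-<u_*$, it admits densities $u>u_*$ with $f(u)$ slightly \emph{larger} than $A_-$.
\item[(b)] If $\rho_->u_*$, it admits densities $u<u_*$ with $f(u)$ slightly \emph{smaller} than $A_-$.
\end{itemize}

\subsection{Selection of the steady state}

We show that the first family never occurs, while a reservoir of density $\rho_->u_*$ can fall short of $A_-$. The possible loss is measured by replacing the maxima in \eqref{eq:A} with maximal averages:
\begin{equation}\label{eq:B}
B_-:=\sup_{r>0}\frac1r\int_{\theta_--r}^{\theta_-}\hat f(\vartheta)\,d\vartheta,\qquad
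B_+:=\sup_{r>0}\frac1r\int_{\theta_+}^{\theta_++r}\hat f(\vartheta)\,d\vartheta .
\end{equation}
Theorem \ref{thm:current} places the stationary current between $\min\{B_-,B_+\}$ and $\min\{A_-,A_+\}$. The two bounds agree whenever $\rho_-\le\rho_+$. Theorem \ref{thm:density} identifies the bulk density, and Theorem \ref{thm:example} shows that the upper bound need not be attained.

\subsubsection{Relative entropy}

Our argument resembles the form of the entropy method that Xu and Zhao \cite{XZ} use for equilibrium perturbations, following Jara and Menezes \cite{JM}. They keep the dissipation in the entropy inequality. An integration by parts along a \emph{flow} then spends it on replacing a local nonlinear term by a block average. Their cost is quadratic in the size of the block.

We spend the dissipation along the flow that joins two sites at distance $\lambda$, which is the indicator of the interval between them. The quantity summed along this flow is the local entropy itself. Our cost is linear in $\lambda$, so blocks of macroscopic size are within reach. The resulting functional \eqref{eq:functional} is a microscopic version of the div--curl argument \cite{Tar}, in the interaction form of \cite{GP,GJO}.

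Several ideas in this step are borrowed. Entropy balances for marginals go back to \cite{HS}, and the link between microscopic and macroscopic entropy is studied in \cite{Kos}. The comparison of entropy production with the cost of a deviation is due to Jensen and Varadhan \cite{Var}. In the interior, one entropy suffices by \cite{Pan,DOW}. We know of no published result that gives the estimates we need without attractiveness, so Section \ref{sec:entropy} proves them in full.

\subsubsection{Nucleation at the reservoir}

The entropy inequality leaves the states (a) in place, and we remove them by using the noise. Suppose that the current exceeds $f(\rho_-)$. With positive probability, the reservoir stays idle for a long time, and a region of low density opens next to it. While this region exists, the reservoir injects at rate exactly $f(\rho_-)$. This is less than the bulk carries away, so the region grows. The failure probabilities are summable over dyadic time scales, and with positive probability the region survives forever. This contradicts stationarity; see Proposition \ref{prop:half}.

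\section{Driven lattice gas with open boundaries}

Fix integers $K\ge1$ and $R\ge2$, and consider configurations $\eta\in\{0,\dots,K\}^{\mathbb Z}$. The bond $x$ joins the sites $x$ and $x+1$. A \emph{move} is a pair $b=(x,\pm)$: the move $(x,+)$ carries a particle from $x$ to $x+1$, and $(x,-)$ carries one back. We write $\eta^b$ for the result, $\bar b$ for the opposite move at the same bond, and $\nabla_b\vf(\eta)=\vf(\eta^b)-\vf(\eta)$. The generator is
\[
\cL\vf=\sum_bc_b\nabla_b\vf .
\]
The rates $c_b\ge0$ are translation covariant, depend only on $\eta_{x-R+1},\dots,\eta_{x+R}$, and vanish when the move is impossible. We assume the following.
\begin{itemize}
\item[(H1)] If $b$ is possible in $\eta$, then $c_b(\eta)+c_{\bar b}(\eta^b)>0$.
\item[(H2)] There is a matrix $W$ with positive entries such that the measure $\prod_xW(\eta_x,\eta_{x+1})$ is stationary on every sufficiently long ring.
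\end{itemize}

\subsection{Equilibrium states}

Let $e^{G(\theta)}$ and $r_\theta$ be the Perron eigenvalue and right eigenvector of the matrix $W(i,j)e^{\theta j}$. The stationary Markov chain with transition probabilities
\begin{equation}\label{eq:kernel}
p_\theta(i,j)=W(i,j)\,e^{\theta j-G(\theta)}\,r_\theta(j)/r_\theta(i)
\end{equation}
has density $u=G'(\theta)$. This defines a smooth increasing bijection $u\mapsto\theta(u)$ from $(0,K)$ onto $\bR$. We denote the law of the chain by $\nu_u$ and its expectation by $E_u$.

The ratios $r_\theta(i)/r_\theta(j)$ are bounded uniformly in $\theta$, so
\begin{equation}\label{eq:doeblin}
C^{-1}\le p_\theta(i,j)\,e^{-\theta j}\sum_{j'=0}^Ke^{\theta j'}\le C .
\end{equation}
Hence the chains mix exponentially fast, uniformly in $u$. The kernels and the measures extend continuously to $u\in[0,K]$, and $\theta(u)$ has logarithmic singularities at the ends. Our last assumption concerns the flux $f(u):=E_u[c_{(0,+)}-c_{(0,-)}]$.
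\begin{itemize}
\item[(H3)] The function $f$ is strictly concave on $[0,K]$.
\end{itemize}
The flux is smooth in $(0,K)$ and $|f(u)|\le C\min\{u,K-u\}$. Therefore $f\in C^1[0,K]$, $f\ge0$, and $f$ has a unique maximizer $u_*$.

\subsection{Steady states of the open system}

Fix $\rho_\pm\in(0,K)$ and let $N>2R$. The open system lives on the sites $1,\dots,N$ and uses the bonds $0,\dots,N$. Its rates $c_b^N$ are the averages of $c_b$ over the missing sites. Those on the left are drawn from $\nu_{\rho_-}(\cdot\,|\,\eta_1)$ and those on the right from $\nu_{\rho_+}(\cdot\,|\,\eta_N)$. A move at bond $0$ or $N$ changes only the inner site. This is the usual coupling to reservoirs, \emph{cf.}\ \cite{HKPS}.

Let $\pi_N$ be any stationary distribution of the open system. Its current
\[
J_N:=E_{\pi_N}\big[c^N_{(x,+)}-c^N_{(x,-)}\big]
\]
does not depend on $x$. Recall $A_\pm$ and $B_\pm$ from \eqref{eq:A} and \eqref{eq:B}.

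\begin{theorem}\label{thm:current}
Assume (H1)--(H3). For all $\rho_\pm\in(0,K)$,
\[
\min\{B_-,B_+\}\le\liminf_{N\to\infty}J_N\le\limsup_{N\to\infty}J_N\le\min\{A_-,A_+\}.
\]
In particular, if $\rho_-\le\rho_+$, then $\lim_NJ_N=\min_{\rho_-\le u\le\rho_+}f(u)$.
\end{theorem}

\begin{theorem}\label{thm:density}
Assume (H1)--(H3). Put $\rho=\rho_-$ if $\rho_-<u_*$ and $f(\rho_-)<B_+$. Put $\rho=\rho_+$ if $\rho_+>u_*$ and $f(\rho_+)<B_-$. In either case $J_N\to f(\rho)$, and for every $\vf\in C[0,1]$ and $\ve>0$,
\[
\lim_{N\to\infty}\pi_N\bigg\{\Big|\frac1N\sum_{x=1}^N\eta_x\,\vf\big(\tfrac xN\big)-\rho\int_0^1\vf\Big|>\ve\bigg\}=0 .
\]
\end{theorem}

Among the pairs with $\rho_-\le\rho_+$, Theorem \ref{thm:density} omits only the coexistence line, on which $\rho_-\le u_*\le\rho_+$ and $f(\rho_-)=f(\rho_+)$. Across this line the bulk density jumps from $\rho_-$ to $\rho_+$.

The second half of \eqref{eq:ecp} is false under the same hypotheses. Consider the totally asymmetric KLS model with $K=1$ and
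\begin{equation}\label{eq:example}
c_{(x,+)}(\eta)=\eta_x(1-\eta_{x+1})\big(\kappa\eta_{x-1}+1-\eta_{x-1}\big),\qquad c_{(x,-)}=0,\qquad\kappa=\tfrac1{50}.
\end{equation}

\begin{theorem}\label{thm:example}
The rates \eqref{eq:example} satisfy (H1)--(H3). If $\rho_-\ge0.992$ and $\rho_+\le u_*$, then for every $N\ge5$,
\[
J_N\le\tfrac47\kappa<\tfrac{108}{185}\kappa\le f(u_*)=\max_{\rho_+\le u\le\rho_-}f(u).
\]
\end{theorem}

\begin{remark}
Up to exchanging particles with holes and left with right, \eqref{eq:example} is the model in which Antal and Sch\"utz \cite{AS} observed the reentrant transition. Theorem \ref{thm:example} is an elementary confirmation of that effect. The model is not attractive, since adding a particle at $x-1$ slows down the jump into $x+1$. Theorems \ref{thm:current} and \ref{thm:density} apply to it.
\end{remark}

\begin{remark}
Strictly convex fluxes are covered by reflection. We prove nothing for fluxes with inflection points, and we do not determine the limit of $J_N$ when the two bounds in Theorem \ref{thm:current} differ.
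\end{remark}

\section{Macroscopic evolution and the stationary current}

In this section we prove Theorems \ref{thm:current} and \ref{thm:density}. Constants $C$, $c>0$ may change from line to line.

We often use the \emph{mirror image} $\tilde\eta_x=K-\eta_{N+1-x}$. It is again an open system satisfying (H1)--(H3), with flux $f(K-u)$, chemical potential $-\theta(K-u)$ and reservoir densities $K-\rho_+$, $K-\rho_-$. It has the same current, and it exchanges the roles of the two reservoirs.

Fix $0\le t_0<T$. Let $\bP_N$ be the law of the open system started from an arbitrary distribution, with the bonds $0$ and $N$ closed during a deterministic time interval $[0,\tau_N]$, where $\tau_N\le t_0N$. For integers $k\ge0$ and $0\le x\le N$, define the height function by
\[
Nh_N\big(\tfrac kN,\tfrac xN\big):=\big(\text{net number of jumps across bond $x$ up to time }k\big)-\sum_{y=1}^x\eta_y(0).
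\]
By bilinear interpolation, $h_N\in C([0,T]\times[0,1])$. The difference $h_N(t,0)-h_N(t,x)$ is the rescaled mass in $[0,x]$ at time $tN$.

Call $h\in C([0,T]\times[0,1])$ \emph{admissible} if the following conditions hold for $h$, and also for its mirror image $h(t,1-x)-h(0,1)-Kx$ in the mirrored model.
\begin{itemize}
\item[(i)] $h$ is Lipschitz, $u:=-\partial_xh\in[0,K]$, and $\partial_th=f(u)$ a.e.
\item[(ii)] $\partial_ts(u)+\partial_xq(u)\le0$ as a distribution on $(0,T)\times(0,1)$.
\item[(iii)] For every nonnegative $\psi\in C_c^\infty(t_0,T)$,
\[
\limsup_{\delta\downarrow0}\frac1\delta\int_0^T\!\!\int_0^\delta\psi(t)\,q(u)\,dx\,dt\le0 .
\]
\end{itemize}
The next result is proved in Section \ref{sec:entropy}.

\begin{proposition}\label{prop:macro}
Let $h\in C([0,T]\times[0,1])$. Suppose that, along a sequence $N\to\infty$, there are events $\cA_N$ with $\log\bP_N(\cA_N)=o(N)$ and $\sup_{\cA_N}\|h_N-h\|_\infty\to0$. Then $h$ is admissible.
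\end{proposition}

\begin{corollary}\label{cor:macro}
The laws of $h_N$ are tight, and every limit is concentrated on admissible functions. If a closed set $\mathcal F$ contains no admissible function, then $\bP_N(h_N\in\mathcal F)\le e^{-cN}$ for large $N$, uniformly in the initial distribution and in $\tau_N$.
\end{corollary}

\begin{proof}
The jumps at each bond are dominated by a Poisson process of constant rate. Hence, outside an event of probability $e^{-c(\delta)N}$, the function $h_N$ varies by at most $C\delta$ on every square of side $\delta$.

Let $\mathcal B_N$ be events of probability $e^{-o(N)}$. The laws of $h_N$ conditioned on $\mathcal B_N$ are then tight. Let $h$ belong to the support of a limit. For each $\delta>0$, the event $\mathcal B_N\cap\{\|h_N-h\|_\infty<\delta\}$ has probability $e^{-o(N)}$ along the subsequence. Letting $\delta\to0$ slowly, Proposition \ref{prop:macro} shows that $h$ is admissible.

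The first claim follows by taking for $\mathcal B_N$ the whole space. If the second claim failed, the choice $\mathcal B_N=\{h_N\in\mathcal F\}$ would produce an admissible function in $\mathcal F$.
\end{proof}

Extend $f$ to a strictly concave $C^1$ function on $\bR$ with $f(u)/|u|\to-\infty$ as $|u|\to\infty$. The function $f^\sharp(v):=\max_u\{f(u)-uv\}$ is $C^1$ and superlinear, and $(f^\sharp)'(f'(u))=-u$. For $z=(t,x)$ and $z'=(t',x')$ with $t'<t$, put
\[
d(z',z):=(t-t')\,f^\sharp\Big(\frac{x-x'}{t-t'}\Big).
\]
For every $\sigma\in\bR$,
\begin{equation}\label{eq:dlin}
d(z',z)\ge f(\sigma)(t-t')-\sigma(x-x'),
\end{equation}
with equality if $x-x'=f'(\sigma)(t-t')$. The following Hopf--Lax formula is proved in Appendix \ref{app:hl}.

\begin{lemma}\label{lem:hl}
If $h$ is admissible, then
\begin{equation}\label{eq:hl}
h(z)\le h(z')+d(z',z)\qquad\text{whenever }t'<t .
\end{equation}
Fix $t_1\ge0$. If $t>t_1$ and $0<x<1$, equality holds for some $z'$ with $t_1\le t'<t$ that lies on the bottom $\{t'=t_1\}$ or on one of the sides $\{x'=0\}$, $\{x'=1\}$.
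\end{lemma}

Write $H(t)=h(t,0)$. For $t>t_1$, let $F(t)$ be the minimum of $h(z')+d(z',(t,0))$ over the points $z'$ with $t_1\le t'<t$ on the bottom or on the \emph{right} side. Thus $H\le F$, and $F$ is the largest inflow that the bulk can accept.

\begin{lemma}\label{lem:boundary}
Let $h$ be admissible. At almost every $t>\max\{t_0,t_1\}$ with $H(t)<F(t)$, we have $H'(t)\ge B_-$. If $\rho_-<u_*$, then $H'(t)=f(\rho_-)$ at almost every such $t$.
\end{lemma}

\begin{proof}
Suppose that $H(\bar t)<F(\bar t)$. Replace the endpoint $(t,0)$ in the definition of $F$ by a nearby point $z$. Since $f^\sharp$ is superlinear, the minimum is continuous in $z$, so it exceeds $h(z)$ on a neighbourhood $U$ of $(\bar t,0)$.

For $z=(t,x)\in U$ with $x>0$, the point $z'$ of Lemma \ref{lem:hl} therefore lies on the left side. The function $h(z')+d(z',\cdot)$ touches $h$ from above at $z$. If $h$ is differentiable at $z$, this gives $f'(u(z))=x/(t-t')>0$. Hence $u<u_*$ a.e.\ in $U$.

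The function $\hat f$ increases on $(-\infty,\theta(u_*)]$. So for $u\le u_*$ and $\vartheta_0\le\theta(u_*)$, the oriented integral of $\hat f-f(u)$ from $\theta(u)$ to $\vartheta_0$ is nonnegative. By \eqref{eq:pair},
\[
q(u)\ge\int_{\vartheta_0}^{\theta_-}\hat f(\vartheta)\,d\vartheta-(\theta_--\vartheta_0)f(u).
\]
Insert this in (iii), with $\psi$ supported near $\bar t$. By (i),
\[
\frac1\delta\int_0^T\!\!\int_0^\delta\psi f(u)\,dx\,dt=-\frac1\delta\int_0^T\!\!\int_0^\delta\psi'h\,dx\,dt\longrightarrow\int_0^T\psi H'\,dt .
\]
It follows that, almost everywhere near $\bar t$,
\[
(\theta_--\vartheta_0)H'\ge\int_{\vartheta_0}^{\theta_-}\hat f(\vartheta)\,d\vartheta .
\]
The choices $\vartheta_0<\theta_-$ give $H'\ge B_-$. Here the restriction $\vartheta_0\le\theta(u_*)$ does not change the supremum in \eqref{eq:B}, because $\hat f$ decreases beyond $\theta(u_*)$. If $\rho_-<u_*$, then $B_-=f(\rho_-)$, and letting $\vartheta_0\downarrow\theta_-$ gives $H'\le f(\rho_-)$.
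\end{proof}

\begin{lemma}\label{lem:min}
Let $h$ be admissible with $t_0=0$, and put $M_\sigma(t):=\min_{x}\{h(t,x)+\sigma x\}$. For $t_1<t_2$,
\[
M_\sigma(t_2)-M_\sigma(t_1)\ge\min\{f(\sigma),B_-,B_+\}\,(t_2-t_1).
\]
The term $B_-$ can be omitted if $x=0$ is not a minimizer at any time in $(t_1,t_2]$.
\end{lemma}

\begin{proof}
Let $\alpha$ be smaller than the asserted rate, and let $z=(t,x)$ minimize $h+\sigma x-\alpha t$ on $[t_1,t_2]\times[0,1]$. It suffices to show that $t=t_1$. Suppose that $t>t_1$.

By \eqref{eq:dlin} and $\alpha<f(\sigma)$, equality in \eqref{eq:hl} for some $z'$ with $t_1\le t'<t$ would give a smaller value at $z'$. Thus $x\in\{0,1\}$ by Lemma \ref{lem:hl}. If $x=0$, the same observation gives $H(t)<F(t)$. Lemma \ref{lem:boundary} then yields $H'\ge B_->\alpha$ a.e.\ just before $t$, which again contradicts minimality. The case $x=1$ is the mirror image. Under the additional assumption, the case $x=0$ does not arise.
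\end{proof}

\subsection{Proofs of Theorems \ref{thm:current} and \ref{thm:density}}

The \emph{half-line system} is the process on the sites $1,2,\dots$ with the left reservoir only. It is a Feller process for which the local functions form a core, \emph{cf.}\ \cite[Chapter I]{Lig85}. Its instantaneous current at bond $0$ is a local function, denoted by $j_0$. The next statement excludes the states (a) of the introduction. We prove it in Subsection \ref{sub:half}.

\begin{proposition}\label{prop:half}
If $\rho_-<u_*$, every stationary distribution $\pi$ of the half-line system satisfies $E_\pi[j_0]\le f(\rho_-)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:current}]
Take $t_0=0$ and start from $\pi_N$. Pass to a subsequence along which $J_N\to J$ and $h_N$ converges in law to an admissible $h$. The Poisson domination gives uniform integrability, so $E[H(t)]=Jt$. The variable $M_\sigma(t)-H(t)$ is a function of the density profile at time $t$, whose law does not depend on $t$. Hence
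\begin{equation}\label{eq:mean}
E\big[M_\sigma(t)-M_\sigma(0)\big]=Jt .
\end{equation}
Lemma \ref{lem:min} with $\sigma=u_*$ gives $J\ge\min\{B_-,B_+\}$.

Condition (i) gives $J\le f(u_*)$, which is the bound $J\le A_-$ when $\rho_-\ge u_*$. Suppose that $\rho_-<u_*$. Along a further subsequence, $\pi_N$ converges on local functions to a stationary distribution $\pi$ of the half-line system, and $E_\pi[j_0]=J$. Proposition \ref{prop:half} gives $J\le f(\rho_-)=A_-$. The bound $J\le A_+$ is the mirror image.

Finally, $B_-=A_-=f(\rho_-)$ if $\rho_-\le u_*$, and $A_-\ge B_->f(\rho_-)$ otherwise. The mirrored statements hold at the right end. Checking the three possible positions of $u_*$, both bounds equal $\min\{f(\rho_-),f(\rho_+)\}$ when $\rho_-\le\rho_+$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:density}]
By symmetry, we treat the first case. Theorem \ref{thm:current} gives $J=f(\rho_-)=B_-<B_+$. Let $h$ be as in the previous proof, with $T>1/v$, where $v=f'(\rho_-)>0$.

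Fix $\sigma\in(\rho_-,u_*)$. The function $M_\sigma(t)-Jt$ is nondecreasing by Lemma \ref{lem:min}, so it is almost surely constant by \eqref{eq:mean}. If $x=0$ failed to be a minimizer at some time, it would fail on a whole interval. On that interval $M_\sigma$ would grow at rate at least $\min\{f(\sigma),B_+\}>J$, which is impossible. Therefore $M_\sigma(t)=H(t)=Jt$. Letting $\sigma\downarrow\rho_-$ along a sequence, we get $h(t,x)\ge Jt-\rho_-x$.

In the other direction, \eqref{eq:hl} with $z'=(T-x/v,0)$ gives $h(T,x)\le JT-\rho_-x$. So the limiting profile at time $T$ is the constant $\rho_-$. The claim follows from stationarity.
\end{proof}

\subsection{Proof of Proposition \ref{prop:half}}\label{sub:half}

Let $Y(t)$ be the net number of particles that have entered the half-line by time $t$. Fix $\sigma\in(u_*,K)$ with $f(\sigma)>f(\rho_-)$. We claim that for \emph{every} initial configuration $\eta$,
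\begin{equation}\label{eq:claim}
\bP_\eta\Big(\liminf_{t\to\infty}Y(t)/t\le f(\sigma)\Big)>0 .
\end{equation}

Assume this for the moment and start the system from $\pi$. The martingale $Y(t)-\int_0^tj_0(\eta(t'))\,dt'$ is $o(t)$ almost surely. By the ergodic theorem, $Y(t)/t$ converges to a bounded shift-invariant variable $Z$ with mean $E_\pi[j_0]$. Put $\zeta(\eta)=E_\eta[Z]$. Then $\zeta(\eta(t))$ is a martingale converging to $Z$, while $E[(\zeta(\eta(t))-Z)^2]$ does not depend on $t$. Hence $Z=\zeta(\eta(0))$ almost surely, and \eqref{eq:claim} forces $Z\le f(\sigma)$. The proposition follows by letting $f(\sigma)\downarrow f(\rho_-)$.

We turn to \eqref{eq:claim}. Construct the half-line system and the system of length $N$ from the same Poisson clocks. Their discrepancies start near $N$ and advance by at most $2R$ sites at each ring. So there is $T_*>0$ such that, outside an event of probability $e^{-cN}$, the two systems have the same jumps at bond $0$ up to time $T_*N$. For $T\le T_*$, we may therefore apply Corollary \ref{cor:macro} to $Y$. We distinguish two cases.

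\emph{Case 1: $\sum_{y=1}^n\eta_y\ge\sigma n$ for infinitely many $n$.} For such $n$ take $N=Ln$, where the integer $L$ is so large that $T:=(L|f'(\sigma)|)^{-1}\le T_*$. Then $h_N(0,1/L)\le-\sigma/L$. For an admissible $h$ with this property, \eqref{eq:hl} and the equality case of \eqref{eq:dlin} give $H(T)\le f(\sigma)T$. By Corollary \ref{cor:macro}, for each $\ve>0$ we have $Y(TN)\le(f(\sigma)+\ve)TN$ with probability tending to one. Thus the event in \eqref{eq:claim} has probability one.

\emph{Case 2: $\sum_{y=1}^n\eta_y\le\sigma n+C_\eta$ for all $n$.} Choose $\alpha\in(f(\rho_-),f(\sigma))$ and $\delta\in(0,f(\sigma)-\alpha)$. Put $t_0=1/L$ and $T=2/L$, where the integer $L$ is so large that $T\le T_*$ and $f(\sigma)T\le K-\sigma$. Consider the closed set
\[
\mathcal F:=\big\{h:\ h(0,x)\ge-\sigma x-\delta t_0\text{ for all }x,\quad H(t_0)\le\alpha t_0,\quad H(T)\ge\alpha T\big\}.
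\]

We show that $\mathcal F$ contains no admissible $h$. Take such an $h$, and define $F$ with $t_1=0$. By \eqref{eq:dlin}, each point of the bottom contributes at least $f(\sigma)t-\delta t_0$ to $F(t)$. On the right side we have $h(t',1)\ge h(0,1)$, because $f\ge0$. Also $d((t',1),(t,0))\ge K$, by \eqref{eq:dlin} with $K$ in place of $\sigma$. These points contribute at least $K-\sigma-\delta t_0$. Consequently
\[
F(t)\ge f(\sigma)t-\delta t_0>\alpha t,\qquad t\in[t_0,T].
\]
In particular $H(t_0)<F(t_0)$. As long as $H<F$, Lemma \ref{lem:boundary} gives $H'=f(\rho_-)<\alpha$, so that $H(t)\le\alpha t<F(t)$. Hence this regime lasts until time $T$, and $H(T)<\alpha T$. This is a contradiction.

Let $\bP_\eta^\tau$ be the law of the half-line system with bond $0$ closed during $[0,\tau]$. Apply Corollary \ref{cor:macro} to $\mathcal F$ with $N=Ln$. The condition on $h_N(0,\cdot)$ holds once $n\ge C_\eta/\delta$. For all large integers $n$ and all $\tau\le n$, we obtain
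\[
\bP_\eta^\tau\big(Y(n)\le\alpha n,\ Y(2n)\ge2\alpha n\big)\le e^{-cn}.
\]
Under $\bP^\tau_\eta$ we have $Y(\tau)=0$. Therefore, for a large integer $\tau$,
\[
\bP_\eta^\tau\big(Y(2^k\tau)\le\alpha2^k\tau\text{ for all }k\ge0\big)\ge1-\sum_{k\ge0}e^{-c2^k\tau}\ge\frac12 .
\]
The law $\bP_\eta^\tau$ is $\bP_\eta$ conditioned on the clocks of bond $0$ being silent during $[0,\tau]$. This event has positive probability, and \eqref{eq:claim} follows. \qed

\section{Relative entropy for the open lattice gas}\label{sec:entropy}

This section proves Proposition \ref{prop:macro}. Time is not rescaled here and runs over $[0,TN]$. We abbreviate $\nu=\nu_{\rho_-}$.

We start with some equilibrium identities. Let $c_b^\dagger(\eta)$ be $c_b(\eta^{\bar b})$ multiplied by the ratio of the weights $\prod W$ of $\eta^{\bar b}$ and $\eta$, and let it be zero if $\bar b$ is impossible in $\eta$. It depends on the same sites as $c_b$. For every $u$ and every bounded $\vf$,
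\begin{equation}\label{eq:dual}
E_u\big[c_b\,\vf(\eta^b)\big]=E_u\big[c_b^\dagger\vf\big].
\end{equation}

Let $w_x$ be the sum of $c_b^\dagger-c_b$ over the two moves at bond $x$. By (H2), $\sum_xw_x=0$ on configurations with finitely many particles. For these, put $\gamma_x:=\sum_{y\ge x}w_y=-\sum_{y<x}w_y$. The two expressions show that $\gamma_x$ depends only on the sites within distance $R$ of $x$. It is thus defined on all configurations, and
\begin{equation}\label{eq:grad}
w_x=\gamma_x-\gamma_{x+1}.
\end{equation}
For local $\vf$ and large $k$ we get $E_u[\cL\vf]=E_u[\vf\,(\gamma_{-k}-\gamma_k)]$. Letting $k\to\infty$ shows that $E_u[\cL\vf]=0$.

Applying \eqref{eq:dual} at bond $0$ with $\vf=\eta_z$ gives
\[
\Cov_u(\gamma_0,\eta_z)-\Cov_u(\gamma_0,\eta_{z-1})=f(u)\big(\mathbf 1_{\{z=1\}}-\mathbf 1_{\{z=0\}}\big).
\]
Hence $\frac d{d\theta}E_u[\gamma_0]=\sum_z\Cov_u(\gamma_0,\eta_z)=-f(u)$, a relation of the type found in \cite{TV}. Comparing with \eqref{eq:pair},
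\begin{equation}\label{eq:q}
q(u)=s'(u)f(u)+E_u[\gamma_0]-E_{\rho_-}[\gamma_0].
\end{equation}

We next introduce the conditioned dynamics. Let $\bP_N'$ be the same dynamics as $\bP_N$, started from $\nu$, and set
\[
\bQ_N:=(1-N^{-1})\,\bP_N(\cdot\,|\,\cA_N)+N^{-1}\bP_N'.
\]
Let $\mu_t$ be the law of $\eta(t)$ under $\bQ_N$. It is strictly positive, and we denote its expectation by $\langle\cdot\rangle$. Let $a_b(t,\eta)\,dt$ be the expected number of jumps $\eta\to\eta^b$ during $dt$. The density $a_b$ vanishes wherever $c_b^N$ does, and for a.e.\ $t$,
\[
\sum_\eta\vf(\eta)\,\partial_t\mu_t(\eta)=\sum_b\sum_\eta a_b\nabla_b\vf .
\]

For an interval $I$, define the \emph{local entropy} from the marginals on $I$:
\[
S_I(\eta):=\log\frac{\mu_t^I(\eta_I)}{\nu^I(\eta_I)},\qquad S:=S_{[1,N]}.
\]
Define $c_b^{N,\dagger}$ by requiring \eqref{eq:dual} for $c_b^N$ under $\nu^{[1,N]}$. It is bounded, and equals $c_b^\dagger$ away from the two ends. Put
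\[
a_b^\circ(\eta):=\mu_t(\eta)\,c_b^N(\eta),\qquad
a_b^\dagger(\eta):=\mu_t(\eta^b)\,c_b^{N,\dagger}(\eta^b)=a_b^\circ(\eta)\,e^{\nabla_bS(\eta)} .
\]
With $\Ent(\alpha|\beta):=\alpha\log(\alpha/\beta)-\alpha+\beta\ge0$, we have the pointwise identity
\begin{equation}\label{eq:pointwise}
a_b\nabla_bS=a_b^\dagger-a_b^\circ+\Ent(a_b|a_b^\circ)-\Ent(a_b|a_b^\dagger).
\end{equation}
The \emph{cost} and the \emph{dissipation} of the move $b$ are
\[
\cC_b:=\sum_\eta\Ent(a_b|a_b^\circ),\qquad\cD_b:=\sum_\eta\Ent(a_b|a_b^\dagger).
\]
We claim that
\begin{equation}\label{eq:apriori}
\int_0^{TN}\sum_b\cC_b\,dt=o(N),\qquad\int_0^{TN}\sum_b\cD_b\,dt\le CN .
\end{equation}

For bounded functions $\xi_b(t,\eta)$, the variable
\[
\exp\Big\{\sum_{\text{jumps}}\xi_b(t,\eta(t-))-\int_0^{TN}\sum_bc_b^N\big(e^{\xi_b}-1\big)dt\Big\}
\]
has mean one under both $\bP_N$ and $\bP_N'$. Jensen's inequality gives
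\[
\int_0^{TN}\sum_b\sum_\eta\big[a_b\xi_b-a_b^\circ(e^{\xi_b}-1)\big]dt\le-\log\bP_N(\cA_N).
\]
The supremum over $\xi$ yields the first bound in \eqref{eq:apriori}. For the second, \eqref{eq:pointwise} gives
\[
\frac d{dt}\langle S\rangle=\sum_b\av{c_b^{N,\dagger}-c_b^N}+\sum_b(\cC_b-\cD_b).
\]
The first sum is bounded by \eqref{eq:grad}, and $0\le\langle S\rangle\le CN$. This proves the claim.

\subsection{Local equilibrium}

\begin{lemma}[Integration by parts]\label{lem:ibp}
Suppose that $\langle e^{|\Phi|/C_0}\rangle\le C_0$. There is $C=C(C_0)$ such that for all $\delta\in(0,1]$,
\[
\Big|\sum_\eta a_b\Phi(\eta)-\av{c_b^N\Phi}\Big|\le\delta+\frac{C\,\cC_b}\delta,\qquad
\Big|\sum_\eta a_b\Phi(\eta^b)-\av{c_b^{N,\dagger}\Phi}\Big|\le\delta+\frac{C\,\cD_b}\delta .
\]
\end{lemma}

\begin{proof}
We have $\alpha\xi\le\Ent(\alpha|\beta)+\beta(e^\xi-1)$. Taking $\xi=r\Phi$ with $|r|\le1/(2C_0)$ gives $r\sum_\eta(a_b-a_b^\circ)\Phi\le\cC_b+Cr^2$. Choose $r=\pm c\delta$. The second bound is obtained in the same way from $a_b^\dagger$.
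\end{proof}

The lemma applies to $\Phi=S_{I'}-S_I$ when $I\subset I'$ and $|I'\setminus I|\le R$. Indeed, the conditional probability $p$ of the added sites given $\eta_I$ satisfies $\langle p^{-1/2}\rangle\le(K+1)^R$. For the same reason $\langle e^{|S_I|/2}\rangle\le C^{|I|}$, so the lemma also applies to $S_I/|I|$.

Fix a large integer $\ell$, independent of $N$. For $2\ell\le y\le N-2\ell$, let $\bar u_y$ be the average of $\eta$ over the block $\Lambda_y=[y-\ell,y+\ell]$. Let $e_y(t)$ be the sum of $\cC_b+\cD_b$ over the moves within distance $2\ell$ of $y$. By \eqref{eq:apriori},
\begin{equation}\label{eq:e}
\int_0^{TN}\sum_ye_y\,dt\le C\ell N .
\end{equation}
We write $X\approx X'$ if $|X-X'|\le\delta_\ell+C_\ell\sum e_y$, where the sum runs over the one or two sites under discussion and $\delta_\ell\to0$ as $\ell\to\infty$. The numbers $\delta_\ell$ and $C_\ell$ may depend on the local functions involved, but not on $N$, $t$ or the sites.

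\begin{lemma}\label{lem:le}
Fix a local function $g$, with translates $g_y$, and $1\le k\le R$. Uniformly over functions $|\Psi|\le1$ that do not depend on the sites of $\Lambda_y$, and over $x\le y-\ell$,
\begin{align}
\av{\Psi g_y}&\approx\av{\Psi\,E_{\bar u_y}[g]},\label{eq:le1}\\
\av{\Psi g_y\,(S_{[x,y+k]}-S_{[x,y]})}&\approx\av{\Psi\,\tilde g(\bar u_y)},\label{eq:le2}
\end{align}
where
\[
\tilde g(u):=E_u\Big[g\log\frac{\nu_u(\eta_1,\dots,\eta_k\,|\,\eta_0)}{\nu(\eta_1,\dots,\eta_k\,|\,\eta_0)}\Big]
\]
is continuous on $[0,K]$. The same holds with left and right exchanged.
\end{lemma}

\begin{proof}
Lemma \ref{lem:ibp}, applied to bounded functions, shows for each move $b$ inside $\Lambda_y$ that
\[
\sum_\eta\nu(\eta)\,c_b(\eta)\,\big|\nabla_b(\mu_t/\nu)(\eta)\big|=\sum_\eta|a_b^\dagger-a_b^\circ|\approx0 .
\]
Using also $\bar b$ and (H1), we may replace $c_b$ by the indicator that $b$ is possible. Fix the configuration outside $\Lambda_y$ and the number of particles in $\Lambda_y$. The remaining configurations form a connected graph, whose size and ratios of $\nu$-weights are bounded in terms of $\ell$. Let $\mu'$ be obtained from $\mu_t$ by resampling according to $\nu$ on each such graph. Since $\delta$ in Lemma \ref{lem:ibp} is arbitrary, for every $\delta>0$ we get
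\begin{equation}\label{eq:tv}
\|\mu_t-\mu'\|_1\le\delta+C_{\ell,\delta}\,e_y .
\end{equation}

Put $X=\eta_{[x,y]}$ and $Z=\eta_{[y+1,y+k]}$, and let $u^-$ be the average of $\eta$ over $[y-\ell,y]$. By Lemma \ref{lem:ee}, the following hold in $\mu'$-probability as $\ell\to\infty$, uniformly over the graphs. First, $u^--\bar u_y\to0$. Second, the law of $Z$ given all sites up to $y$ approaches the $X$-measurable kernel $k_X:=\nu_{u^-}(Z\in\cdot\,|\,\eta_y)$. Conditioning instead on the sites up to $y-j$, with $j$ large and fixed, and using \eqref{eq:doeblin}, we also see that the law of a fixed window around $y$ approaches $\nu_{\bar u_y}$. Together with \eqref{eq:tv}, this last fact proves \eqref{eq:le1}.

The quantity $E_\mu\|\mu(\cdot\,|X)-k_X\|_1$ is the $\ell^1$ distance between the law of $(X,Z)$ and the law of $X$ composed with $k_X$. It is therefore $2$-Lipschitz in $\mu$. By \eqref{eq:tv},
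\[
\av{\|\mu_t(\cdot\,|X)-k_X\|_1}\approx0 .
\]

Let $\log_\ve p=\log\max\{p,\ve\}$. Since $p\log(\ve/p)\le\ve$, replacing $\log\mu_t(Z|X)$ by $\log_\ve\mu_t(Z|X)$ costs at most $C\ve$ in $L^1(\mu_t)$. The same is true under each $\nu_u$, which shows that $\tilde g$ is continuous. The function $\log_\ve$ is bounded and Lipschitz on $[0,1]$. For fixed $\ve$, we may therefore replace $\mu_t(Z|X)$ by $k_X(Z)$, then $\mu_t$ by $\mu'$, then $u^-$ by $\bar u_y$, and finally the local law by $\nu_{\bar u_y}$. The bounded term $\log\nu(Z|\eta_y)$ is covered by \eqref{eq:le1}. Letting $\ve\to0$ slowly with $\ell$ proves \eqref{eq:le2}.
\end{proof}

By \eqref{eq:kernel}, $\tilde g=s$ when $g=1$ and $k=1$.

We use Lemma \ref{lem:le} for two kinds of products. If the two factors sit at opposite ends of a long interval, we apply the lemma twice, each time taking the factor at the other end as $\Psi$. If they sit at the same end, at distance about $m$ from each other, we apply it once. The resulting $\nu_u$-expectation factorizes by \eqref{eq:doeblin}, up to an error $\ve_m$ that is uniform in $u$ and vanishes as $m\to\infty$. Below, $m>2R$ is fixed before $\ell$.

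\subsection{Entropy balance in an interval}

\begin{lemma}\label{lem:balance}
Let $I=[x,y]\subset[3\ell,N-3\ell]$ with $y-x>4\ell$.
\begin{itemize}
\item[(1)] We have
\[
\frac d{dt}\langle S_I\rangle\le\av{q(\bar u_x)-q(\bar u_y)}+\sum_b\cC_b+\delta_\ell+C_\ell(e_x+e_y).
\]
While bond $0$ is open, this also holds for $I=[1,y]$, with $q(\bar u_x)$ and $e_x$ omitted.
\item[(2)] For $V=\eta_{y-m}-\eta_{x+m}$,
\begin{multline*}
\Big|\sum_b\sum_\eta a_bV\,\nabla_bS_I+\av{(\bar u_y-\bar u_x)\big(q(\bar u_y)-q(\bar u_x)\big)}\Big|\\
\le K\sum_{b\text{ inside }I}(\cC_b+\cD_b)+\ve_m+\delta_\ell+C_\ell(e_x+e_y).
\end{multline*}
\end{itemize}
\end{lemma}

\begin{proof}
Since $\langle\partial_tS_I\rangle=0$, the left-hand side of (1) is the sum in (2) with $V=1$. We treat both weights together and split the moves into three groups.

\emph{Inner moves.} These are the moves at the bonds $x+R-1,\dots,y-R$. Their rates depend only on $\eta_I$. Sum $a_b$, $a_b^\circ$ and $a_b^\dagger$ over the sites outside $I$. The third sum equals the second times $e^{\nabla_bS_I}$, so \eqref{eq:pointwise} holds for these sums with $S_I$ in place of $S$. As $\Ent$ is jointly convex and homogeneous, the two entropy terms add up to at most $\cC_b$ and $\cD_b$. They produce the terms with $\cC_b$ and $\cD_b$ in the statement. By \eqref{eq:grad}, what remains is
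\begin{equation}\label{eq:inner}
\sum_{b\text{ inner}}\av{c_b^\dagger V(\eta^{\bar b})-c_bV}
=\av{V(\gamma_{x+R-1}-\gamma_{y-R+1})}+\sum_{b}\av{c_b^\dagger\nabla_{\bar b}V}.
\end{equation}
The last sum vanishes if $V=1$. In case (2), it is the mean of two local functions, one near each end. By \eqref{eq:dual}, their $\nu_u$-expectations are $\pm E_u[\cL\eta_0]=0$. Hence this sum is $\approx0$.

\emph{Right end.} The moves at the bonds $y-R+1,\dots,y$ change neither $V$ nor $\eta_{[x,y-R]}$. For them $\nabla_bS_I=\nabla_b\Theta$, where $\Theta=S_I-S_{[x,y-R]}$. By Lemma \ref{lem:ibp}, their contribution is
\[
\approx\sum_{b\text{ right}}\av{V(c_b^\dagger-c_b)\,\Theta}.
\]
According to \eqref{eq:le2} and \eqref{eq:kernel}, at density $u\in(0,K)$ the variable $\Theta$ is replaced by
\[
\Theta_u=s'(u)\sum_{z=y-R+1}^y\eta_z+\omega(\eta_y)-\omega(\eta_{y-R})+\text{const},\qquad\omega=\log\frac{r_{\theta(u)}}{r_{\theta_-}} .
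\]
Among these bonds, only $y$ changes the sum over $z$. Every move that changes $\eta_y$ belongs to this group. Therefore, by \eqref{eq:dual},
\[
\sum_{b\text{ right}}E_u\big[(c_b^\dagger-c_b)\Theta_u\big]=-s'(u)f(u)+E_u\big[\cL\omega(\eta_y)\big]=-s'(u)f(u).
\]
The formula extends to $u\in\{0,K\}$ by continuity.

\emph{Left end.} In the same way, the bonds $x-1,\dots,x+R-2$ give $+s'(u)f(u)$. No other move changes $S_I$.

Add the three groups and factorize the products with $V$ as explained above. Together with \eqref{eq:q}, this proves (1) and (2).

It remains to treat $I=[1,y]$. Now all moves at the bonds $0,\dots,y-R$ are inner. For them, $c_b^N=E_{\rho_-}[c_b\,|\,\mathcal G]$, where $\mathcal G$ is generated by $\eta_1,\eta_2,\dots$. By \eqref{eq:dual}, also $c_b^{N,\dagger}=E_{\rho_-}[c_b^\dagger\,|\,\mathcal G]$. So $\gamma_{x+R-1}$ in \eqref{eq:inner} is replaced by $E_{\rho_-}[\gamma_0\,|\,\mathcal G]$.

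Moves at the bonds $z<0$ do not affect the sites $1,2,\dots$, so \eqref{eq:dual} gives $E_{\rho_-}[w_z\,|\,\mathcal G]=0$. Consequently,
\[
E_{\rho_-}[\gamma_0\,|\,\mathcal G]=\lim_{k\to\infty}E_{\rho_-}[\gamma_{-k}\,|\,\mathcal G]=E_{\rho_-}[\gamma_0].
\]
The last assertion of (1) now follows from \eqref{eq:q}.
\end{proof}

\subsection{Blocks at macroscopic distance}

For $u,v\in[0,K]$, define
\begin{equation}\label{eq:Delta}
\begin{aligned}
\Delta(u,v)&:=\big(f(v)-f(u)\big)\big(s(v)-s(u)\big)-(v-u)\big(q(v)-q(u)\big)\\
&\phantom{:}=-\frac12\int_u^v\!\!\int_u^v\big(f'(\alpha)-f'(\beta)\big)\big(s'(\alpha)-s'(\beta)\big)\,d\alpha\,d\beta .
\end{aligned}
\end{equation}
This function is continuous. It is strictly positive for $u\ne v$, because $f'$ strictly decreases and $s'$ strictly increases. The limit $h$ in Proposition \ref{prop:macro} is Lipschitz in $x$, with $u=-\partial_xh\in[0,K]$.

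\begin{lemma}\label{lem:two}
We have
\[
\lim_{\ell\to\infty}\limsup_{N\to\infty}\int_0^T\!\!\int_{3\ell/N}^{1-3\ell/N}E_{\bQ_N}\big|\bar u_{\lfloor Nx\rfloor}(Nt)-u(t,x)\big|\,dx\,dt=0 .
\]
\end{lemma}

\begin{proof}
Fix $\ve\in(0,1/2)$ and an integer $\lambda\in(4\ell,\ve N]$. Write $y=x+\lambda$, $I_x=[x,y]$ and $V_x=\eta_{y-m}-\eta_{x+m}$. With sums over $3\ell\le x<N-3\ell-\lambda$, consider
\begin{equation}\label{eq:functional}
\mathcal I(t):=\sum_x\av{V_x\,S_{I_x}} .
\end{equation}
Then $|\mathcal I|\le CN\lambda$. As $V_x$ depends only on $\eta_{I_x}$, we have $\langle V_x\,\partial_tS_{I_x}\rangle=\frac d{dt}\langle V_x\rangle$. Thus
\begin{equation}\label{eq:dI}
\mathcal I'=\frac d{dt}\sum_x\langle V_x\rangle+\sum_{x,b,\eta}a_bV_x\,\nabla_bS_{I_x}+\sum_{x,b,\eta}a_b\,(\nabla_bV_x)\,S_{I_x}(\eta^b).
\end{equation}
The time integral of the first term is $O(N)$. The second term is evaluated by Lemma \ref{lem:balance}(2). Each move lies inside at most $\lambda$ of the intervals, so by \eqref{eq:apriori} the cost and the dissipation contribute at most $CN\lambda$ to its time integral.

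For the third term, put
\[
\mathcal J_z[\Phi]:=\sum_\eta\Big(a_{(z,+)}\,\Phi(\eta^{(z,+)})-a_{(z,-)}\,\Phi(\eta^{(z,-)})\Big).
\]
Then $\sum_{b,\eta}a_b(\nabla_b\eta_z)\Phi(\eta^b)=\mathcal J_{z-1}[\Phi]-\mathcal J_z[\Phi]$. A summation by parts in $x$ turns the third term into
\begin{equation}\label{eq:sbp}
\sum_x\big(\mathcal J_{y-m}-\mathcal J_{x+m}\big)\big[S_{I_{x+1}}-S_{I_x}\big]
\end{equation}
plus four boundary terms of the form $\pm\mathcal J_z[S_I]$. By Lemma \ref{lem:ibp} for $S_I/|I|$ and \eqref{eq:apriori}, the time integral of each boundary term is $O(N\lambda)$.

In \eqref{eq:sbp}, write
\[
S_{I_{x+1}}-S_{I_x}=\big(S_{[x+1,y+1]}-S_{[x+1,y]}\big)-\big(S_{[x,y]}-S_{[x+1,y]}\big).
\]
For each of these increments $\Phi$, Lemma \ref{lem:ibp} gives $\mathcal J_z[\Phi]\approx\langle j_z^\dagger\Phi\rangle$. Here $j_z^\dagger=c^\dagger_{(z,+)}-c^\dagger_{(z,-)}$, and $E_u[j_z^\dagger]=f(u)$. By Lemma \ref{lem:le}, the summand in \eqref{eq:sbp} is therefore, up to $\ve_m$,
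\[
\approx\av{\big(f(\bar u_y)-f(\bar u_x)\big)\big(s(\bar u_y)-s(\bar u_x)\big)} .
\]

Integrating \eqref{eq:dI} and using \eqref{eq:e}, we obtain
\[
\frac1{N^2}\int_0^{TN}\sum_x\av{\Delta(\bar u_x,\bar u_{x+\lambda})}\,dt\le C(\ve+\ve_m+\delta_\ell)+\frac{C_\ell}N ,
\]
where $C$ does not depend on $\ve$, $m$, $\ell$ or $\lambda$.

For each $\delta>0$ there is $C_\delta$ such that $|u-v|\le\delta+C_\delta\Delta(u,v)$. Average the last estimate over $\lambda$. This compares $\bar u_x$ with the density in $[x,x+\ve N]$. Under $\bQ_N$, that density converges to the corresponding average of $u$, because $h_N\to h$. Hence the $\limsup$ in $\ell$ of the quantity in the statement is at most
\[
C\delta+CC_\delta(\ve+\ve_m)+C\ve+\int_0^T\!\!\int_0^{1-\ve}\Big|\frac1\ve\int_x^{x+\ve}u(t,x')\,dx'-u(t,x)\Big|\,dx\,dt .
\]
Let $m\to\infty$, then $\ve\to0$, then $\delta\to0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:macro}}

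By Lemmas \ref{lem:ibp} and \ref{lem:le}, the mean current at bond $x$ is $\mathcal J_x[1]\approx\langle f(\bar u_x)\rangle$. Its time integral is the increment of $N E_{\bQ_N}[h_N]$, and $E_{\bQ_N}[h_N]\to h$. Average against a test function and use \eqref{eq:e} and Lemma \ref{lem:two}. This gives $\partial_th=f(u)$, and hence (i).

Write $S_I$ as a sum of one-site increments. By \eqref{eq:le2},
\[
\Big|\langle S_I\rangle-\sum_{z}\av{s(\bar u_z)}\Big|\le C\ell+N\delta_\ell+C_\ell\sum_ze_z ,
\]
where $z$ runs over $I\cap[3\ell,N-3\ell]$.

Let $\beta_1$, $\beta_2$ be smooth probability densities with disjoint compact supports in $(0,1)$, that of $\beta_1$ lying to the left. Put $\chi(x)=\int_0^x(\beta_1-\beta_2)$. Multiply Lemma \ref{lem:balance}(1) by $N^{-3}\psi(t/N)\beta_1(x/N)\beta_2(y/N)$, where $0\le\psi\in C_c^\infty(0,T)$. Sum over $x$ and $y$, and integrate by parts in time. Letting $N\to\infty$ and then $\ell\to\infty$, we get from \eqref{eq:apriori}, \eqref{eq:e} and Lemma \ref{lem:two} that
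\begin{equation}\label{eq:weak}
\int_0^T\!\!\int_0^1\big(s(u)\,\psi'\chi+q(u)\,\psi\chi'\big)\,dx\,dt\ge0 .
\end{equation}
The products $\psi\chi$ include multiples of all translates of an approximate identity. This proves (ii).

If $\psi$ is supported in $(t_0,T)$, we may use the intervals $[1,y]$ instead. Then \eqref{eq:weak} holds with $\chi(x)=\int_x^1\beta_2$. By approximation, we can take $\beta_2=\delta^{-1}\mathbf 1_{(0,\delta)}$. The term with $s$ is then $O(\delta)$, and (iii) follows. The same argument applies to the mirror image. \qed

\section{A lattice gas that misses the maximal current}

\begin{proof}[Proof of Theorem \ref{thm:example}]
Condition (H1) is clear. Take $W(1,0)=\kappa$ and let the other entries be $1$. Then
\[
c^\dagger_{(x,+)}(\eta)=(1-\eta_x)\,\eta_{x+1}\big(\kappa\eta_{x+2}+1-\eta_{x+2}\big).
\]
On a ring that is not full, a cluster of particles contributes $1$ to each of $\sum_bc_b$ and $\sum_bc_b^\dagger$ if it has size one, and $\kappa$ otherwise. The two sums agree, which is (H2).

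Under $\nu_u$, let $p=p_\theta(1,1)$ and $\beta=1-p+\kappa p$. By \eqref{eq:kernel}, $p_\theta(1,0)\,p_\theta(0,1)=\kappa\,p_\theta(1,1)\,p_\theta(0,0)$. Hence $p_\theta(0,1)=\kappa p/\beta$, and stationarity of the chain gives
\[
v:=\frac u{1-u}=\frac{\kappa p}{(1-p)\beta}=\frac1{1-p}-\frac1\beta .
\]
A two-state chain is reversible, so the factor $\kappa\eta_{x-1}+1-\eta_{x-1}$ has conditional mean $\beta$ given $\eta_x=1$. Therefore
\[
f(u)=u(1-p)\beta=\kappa(1-u)\,p .
\]

The map $p\mapsto v$ is increasing, with second derivative $2(1-p)^{-3}-2(1-\kappa)^2\beta^{-3}>0$. Its inverse satisfies $p''(v)<0$, so $f''(u)=\kappa\,p''(v)(1-u)^{-3}<0$. This is (H3).

The value $p=4/5$ corresponds to $u=10/37$ and $f(u)=\frac{108}{185}\kappa$. Since $f(u)\le\kappa(1-u)$, we also see that $u_*<0.992$.

Now let $p$, $\beta$ and $v$ refer to $\rho_-\ge0.992$, so that $v\ge124$. At $p=149/150$ the formula above gives $v<113$. Hence $p>149/150$, and $\beta\le\frac1{150}+\kappa=\frac43\kappa$.

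A particle enters at rate $p_\theta(0,1)\beta=\kappa p\le\kappa$ when site $1$ is empty. It moves from site $1$ to site $2$ at rate at most $\beta$. Consequently
\[
J_N\le\kappa\,\pi_N(\eta_1=0),\qquad J_N\le\tfrac43\kappa\,\pi_N(\eta_1=1).
\]
These two inequalities give $J_N\le\frac47\kappa$.
\end{proof}

\appendix
\section{General tools}

\subsection{Equivalence of ensembles}

Fix $\eta_0$ and $\eta_{n+1}$. Give $(\eta_1,\dots,\eta_n)$ the weight $\prod_{x=0}^nW(\eta_x,\eta_{x+1})$, and condition on $\sum_{x=1}^n\eta_x=un$.

\begin{lemma}\label{lem:ee}
As $n\to\infty$, the following hold uniformly in $u$ and in the boundary values. For fixed $k$, the law of $(\eta_1,\dots,\eta_k)$ differs by $o(1)$ from $\nu_u(\cdot\,|\,\eta_0)$. For $n/3\le j\le2n/3$, the difference $j^{-1}\sum_{x=1}^j\eta_x-u$ tends to zero in probability.
\end{lemma}

\begin{proof}
We may assume that $u$ converges. Suppose first that the limit lies in $(0,K)$. The measure is $\nu_u$ conditioned on the boundary values and on the sum. For $|n'-un|$ bounded, the local limit theorem for finite Markov chains \cite{Nag} gives
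\[
\nu_u\Big(\sum_{x=1}^n\eta_x=n',\ \eta_{n+1}=i'\ \Big|\ \eta_0=i\Big)=\frac{\nu_u(\eta_0=i')+o(1)}{\sqrt{2\pi n\,G''(\theta(u))}} .
\]
It holds locally uniformly in $u\in(0,K)$. Indeed, the matrix $W(i,j)e^{(\theta+\mathrm i\xi)j}$ is analytic in $(\theta,\xi)$, and its spectral radius is smaller than $e^{G(\theta)}$ for $\xi\notin2\pi\mathbb Z$.

Bayes' formula now proves the first claim. The second follows because the conditioning has probability of order $n^{-1/2}$, while deviations of block averages are exponentially unlikely under $\nu_u$.

Suppose next that $u\to0$. Exchanging the values at two sites changes the weight by a bounded factor. So the probabilities of $\{\eta_x>0\}$ at different sites are comparable, and each is at most $Cu$. Both claims follow from this and \eqref{eq:doeblin}. The case $u\to K$ is symmetric.
\end{proof}

\subsection{Hopf--Lax formula}\label{app:hl}

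\begin{proof}[Proof of Lemma \ref{lem:hl}]
Along almost every line of velocity $v$, the derivative of $h$ is $f(u)-uv\le f^\sharp(v)$. By continuity, this gives \eqref{eq:hl}.

The next step is the argument of De Lellis, Otto and Westdickenberg \cite{DOW}. We repeat it because $s'$ is unbounded. Let $\zeta\in C^1$, and suppose that $h-\zeta$ has a local minimum at an interior point $z_0$. We claim that
\begin{equation}\label{eq:touch}
\partial_t\zeta(z_0)=f\big(-\partial_x\zeta(z_0)\big).
\end{equation}
After subtracting a quadratic and a constant from $\zeta$, the minimum is strict and equal to zero. Near $z_0$, put $\vf_\delta=(\delta+\zeta-h)_+$. This is a nonnegative Lipschitz test function, and the sets $U_\delta=\{\vf_\delta>0\}$ shrink to $z_0$.

Let $\varpi$ be a limit, as $\delta\to0$, of the distribution of $u$ under normalized Lebesgue measure on $U_\delta$. Since $\int\nabla\vf_\delta=0$, we have $\int u\,d\varpi=-\partial_x\zeta(z_0)$ and $\int f\,d\varpi=\partial_t\zeta(z_0)$. Testing (ii) with $\vf_\delta$ gives
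\[
\int_{U_\delta}\Big[s(u)\big(\partial_t\zeta-f(u)\big)+q(u)\big(\partial_x\zeta+u\big)\Big]\ge0 .
\]
In the limit, $\Cov_\varpi(u,q)\ge\Cov_\varpi(f,s)$. By \eqref{eq:Delta}, this means that $\iint\Delta\,d\varpi\,d\varpi\le0$. So $\varpi$ is a point mass, and \eqref{eq:touch} follows.

Now let $z=(t,x)$ be an interior point with $t>t_1$, at which $h$ is differentiable and $\partial_th=f(u)$. For $\ve>0$, consider
\[
\Phi(z')=h(z')+d(z',z)-\ve(t-t'),\qquad z'\in[t_1,t)\times[0,1].
\]
At $z'=z-r(1,f'(u(z)))$ we have $\Phi(z')=h(z)-\ve r+o(r)$, so $\inf\Phi<h(z)$. On the other hand, $\Phi(z')\ge h(z)-\ve(t-t')$ by \eqref{eq:hl}. Hence the infimum is attained.

The function $\zeta=h-\Phi$ is $C^1$ and satisfies $\partial_{t'}\zeta=f(-\partial_{x'}\zeta)-\ve$. By \eqref{eq:touch}, the minimizer cannot be interior. It therefore lies on the bottom or on a side, and satisfies $h(z')+d(z',z)\le h(z)+\ve T$.

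Since $0<x<1$ and $f^\sharp$ is superlinear, the times $t'$ of these minimizers stay away from $t$. Letting $\ve\to0$ gives equality in \eqref{eq:hl}. The points $z$ considered are dense, and the same compactness extends the result to all $t>t_1$ and $0<x<1$.
\end{proof}

\end{document}
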